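\documentclass[a4paper]{amsart}

\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nor}[1]{\left\| #1 \right\|}
\newcommand{\tn}[1]{\left|\!\left|\!\left| #1 \right|\!\right|\!\right|}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\div}{\operatorname{div}}

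\title[Stochastic flows of Sobolev vector fields]{Stochastic flows of Sobolev vector fields and their Wong--Zakai approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Stratonovich equation with smooth coefficients generates a stochastic flow. This flow is the limit of the ordinary flows obtained by smoothing the Brownian motion, and its support is the closure of the set of controlled flows. We prove all three statements for bounded divergence-free vector fields on the torus, when the noise fields are only in $W^{1,2}$ and the drift is in $W^{1,1}$. No ellipticity is assumed, and the It\^o correction is merely square integrable. The exponent $2$ is optimal: we construct noise fields that belong to $W^{1,p}$ for every $p<2$ and admit no strong solution from a set of initial points of positive measure.
\end{abstract}

\maketitle

\section{Introduction}

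A classical principle of stochastic analysis is that a Stratonovich equation behaves like an ordinary differential equation driven by a very irregular control. Let $b,\sigma_1,\dots,\sigma_m$ be smooth vector fields and let $W$ be a Brownian motion in $\R^m$. Then the equation
\begin{equation}\label{eq_strat}
\mathrm{d}X=b(X)\dd t+\sigma_i(X)\circ\mathrm{d}W^i
\end{equation}
(repeated indices are summed) generates a stochastic flow~\cite{Kunita}. By the Wong--Zakai theorem~\cite{WZ}, this flow is the limit of the flows of
\begin{equation}\label{eq_control}
\dot y=b(y)+v^i(t)\,\sigma_i(y),
\end{equation}
when $v$ is the derivative of the polygonal interpolation of $W$. Other interpolations may add to the drift a combination of the Lie brackets $[\sigma_i,\sigma_j]$~\cite{McShane}. By the Stroock--Varadhan theorem~\cite{SV}, the support of the law of the solution is the closure of the set of solutions of~\eqref{eq_control}, as the control $v$ varies; see also~\cite[chapter VI]{IW}. How much of this survives when the vector fields are not smooth? We study the question for divergence-free fields on the torus $\T^d$, the usual setting for transport noise in fluid dynamics.

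One derivative is enough to formulate the question. If the fields are bounded and Sobolev, then~\eqref{eq_control} has a unique regular Lagrangian flow by the theory of DiPerna and Lions~\cite{DL,Ambrosio}. The It\^o form of~\eqref{eq_strat} is also meaningful, since its drift
\begin{equation}\label{eq_corr}
b+\tfrac12 D\sigma_i\,\sigma_i
\end{equation}
is defined almost everywhere. However, this drift has no regularity at all, even when the $\sigma_i$ are Lipschitz.

For this reason the known constructions of flows ask for more. It\^o equations with Sobolev coefficients are well understood~\cite{Zhang10,FLT,Zhang13,CJ}. Without ellipticity, those results apply to~\eqref{eq_strat} only if~\eqref{eq_corr} is weakly differentiable, which is a condition on the second derivatives of the $\sigma_i$. In~\cite{BFM} Lipschitz noise fields are allowed, under a structural assumption that makes the correction vanish. The rough path approach gives Wong--Zakai approximations for Sobolev drifts, but with noise fields of class $C^3$~\cite{GLN}. With a single derivative, the available theory is linear. Le~Bris and Lions~\cite{LBL,LBLbook} proved uniqueness of finite energy solutions of the Fokker--Planck equation for $\sigma_i\in W^{1,2}$, and discussed consequences for stochastic equations. Le~Jan and Raimond~\cite{LJR} constructed, for much rougher fields, solutions that are flows of random \emph{kernels}, and showed that these need not come from maps. To our knowledge, for degenerate noise with only one derivative, the existence of a flow of \emph{maps}, the Wong--Zakai theorem and the support theorem have all remained open.

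We prove the three statements for $\sigma_i\in L^\infty\cap W^{1,2}$ and $b\in L^\infty\cap W^{1,1}$ (Theorems~\ref{thm_flow}, \ref{thm_WZ} and~\ref{thm_support}). The first two hold also with an additional drift made of Lie brackets $[\sigma_i,\sigma_j]$, which is only in $L^2$. We show by a counterexample that $W^{1,2}$ cannot be replaced by $\bigcap_{p<2}W^{1,p}$. As in the original theorem of DiPerna and Lions, uniqueness holds in the class of measure preserving flows with the composition property. We make no claim about a single initial point, nor about compressible fields.

The main obstacle is that the logarithmic estimate of Crippa and De~Lellis~\cite{CDL} cannot be applied to two solutions, because It\^o's formula produces a difference quotient of~\eqref{eq_corr}. Our starting point is an idea of Rigoni, Stepanov and Trevisan~\cite{RST}, introduced for the commutation of two flows (on that problem see also~\cite{CT,BT}). They recognize integral curves from a Taylor expansion of their increments, with a remainder of zero variation in an integral norm. They control such remainders by maximal function inequalities along maps of bounded compression, so that Lie brackets need only exist almost everywhere. We use a second order, probabilistic form of this criterion. It involves the mean and the mean square of the local error, as in Milstein's theorem for numerical schemes with Lipschitz coefficients~\cite{MT}. We prove that any two incompressible schemes satisfying the criterion have the same limit (Proposition~\ref{prop_main}), and all three theorems follow from this.

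The proof of the proposition rests on two observations. First, incompressibility and independence of increments force the limit law of any such scheme to have finite energy. Hence the uniqueness theorem of Le~Bris and Lions applies, and we apply it to pairs of schemes, in the spirit of~\cite{GK}. Second, the bad term in the logarithmic estimate can be integrated by parts against the law of the two-point motion. It is then controlled by the dissipation of entropy, as in the moment bound of Nash~\cite{Nash}.

\section{Notation and preliminaries}

\subsection{General notation}
Functions on $\T^d=\R^d/\Z^d$ are identified with periodic functions on $\R^d$, and $\dist$ is the distance of $\T^d$. Integrals with no domain are taken over the torus with respect to the Lebesgue measure $\mathcal L^d$, and $\nor{\cdot}_p$ is the norm of $L^p(\T^d)$. For a vector field $V$ and a function $\varphi$ we write $V\varphi:=V\cdot\nabla\varphi$. We fix $T>0$ and an even mollifier $\eta\ge0$ supported in the unit ball, and set $g^\delta:=\eta_\delta*g$, the convolution being in space.

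The notation $A\lesssim A'$ means $A\le CA'$, where $C$ may depend on $d$, $m$, $T$, on the matrix $\Gamma$ below and on bounds for the norms of the coefficients.

\subsection{Coefficients}
Except in Section~\ref{sec_example}, we assume that
\begin{equation}\label{eq_H}\tag{H}
\begin{gathered}
\sigma_1,\dots,\sigma_m\in L^\infty\cap W^{1,2}(\T^d;\R^d),\qquad \div\sigma_i=0,\\
b\in L^\infty((0,T)\times\T^d;\R^d)\cap L^1(0,T;W^{1,1}),\qquad \div b_t=0.
\end{gathered}
\end{equation}
The case $m=0$ is allowed. Given a constant $m\times m$ matrix $\Gamma$ with $\Gamma+\Gamma^{\mathsf T}=\Id$, we consider the It\^o equation
\begin{equation}\label{eq_SDE}
\mathrm{d}X=\sigma_i(X)\dd W^i+B_t(X)\dd t,\qquad B:=b+\Gamma_{ij}\,D\sigma_j\,\sigma_i\in L^\infty(0,T;L^2).
\end{equation}
For $\Gamma=\frac12\Id$ this is~\eqref{eq_strat}. In general it is~\eqref{eq_strat} with $b$ replaced by $b+\frac12\Gamma_{ij}[\sigma_i,\sigma_j]$, where $[\sigma_i,\sigma_j]:=D\sigma_j\,\sigma_i-D\sigma_i\,\sigma_j$. Its generator is
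\[
L_t\varphi:=B_t\varphi+\tfrac12D^2\varphi(\sigma_i,\sigma_i)=b_t\varphi+\Gamma_{ij}\,\sigma_i(\sigma_j\varphi).
\]

\subsection{Incompressible maps}
Given a probability space $(\Omega,\Prob)$, we set $\bP:=\Prob\otimes\mathcal L^d$ on $\Omega\times\T^d$ and denote by $\tn{\cdot}_p$ the norm of $L^p(\bP)$. The symbol $\E$ integrates in $\omega$ only. A measurable map $Y\colon\Omega\times\R^d\to\R^d$ is \emph{incompressible} if $Y-\id$ is periodic and $Y(\omega,\cdot)$ preserves the Lebesgue measure of $\T^d$ for a.e.\ $\omega$. Compositions are taken for fixed $\omega$. Thus $g\circ Y$ is well defined for $g\in L^p(\bP)$, and $\tn{g\circ Y}_p=\tn{g}_p$.

\subsection{Pointwise inequalities for Sobolev functions}
Let $g^*$ be the Hardy--Littlewood maximal function of $g$, so that $\nor{g^*}_2\lesssim\nor g_2$. If $g\in W^{1,2}(\T^d)$, then by~\cite{BH}
\begin{equation}\label{eq_max}
|g(x)-g(y)|\lesssim\dist(x,y)\big(|Dg|^*(x)+|Dg|^*(y)\big)
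\end{equation}
for all $x,y$ outside a negligible set. In particular, a deterministic incompressible map $Y$ satisfies
\begin{equation}\label{eq_incr}
\nor{g\circ Y-g}_2\lesssim\nor{Y-\id}_\infty\nor{Dg}_2 .
\end{equation}

\subsection{Regular flows}
Let $v\in L^1(0,T;\R^m)$. By~\cite{DL,Ambrosio}, there is a unique family $(F^v_{s,t})_{s\le t}$ of deterministic incompressible maps such that, for every $s$ and a.e.\ $x$, the curve $t\mapsto F^v_{s,t}(x)$ solves~\eqref{eq_control} and starts from $x$ at time $s$. It satisfies $F^v_{s,t}\circ F^v_{r,s}=F^v_{r,t}$ a.e. It depends continuously on $v$, for the convergence in measure of trajectories.

Let now $W$ be the canonical Brownian motion in $\R^m$, and let $\mathcal F_{s,t}$ be the completed $\sigma$-algebra generated by its increments in $[s,t]$.

\begin{definition}\label{def_flow}
A regular stochastic flow for~\eqref{eq_SDE} is a family $(X_{s,t})_{0\le s\le t\le T}$ of incompressible maps such that
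\begin{itemize}
\item[(i)] $X_{s,t}$ is $\mathcal F_{s,t}$-measurable, jointly with $x$, and $X_{s,t}\circ X_{r,s}=X_{r,t}$ holds $\bP$-a.e.\ whenever $r\le s\le t$;
\item[(ii)] for every $s$, $\bP$-a.e., the curve $t\mapsto X_{s,t}$ is continuous and
\[
X_{s,t}=\id+\int_s^t\sigma_i(X_{s,r})\dd W^i_r+\int_s^tB_r(X_{s,r})\dd r .
\]
\end{itemize}
\end{definition}

If the coefficients are smooth in space, the classical flow of diffeomorphisms is a regular stochastic flow, since all the fields in the Stratonovich form are divergence-free~\cite[chapter 4]{Kunita}. We measure the distance between two flows by
\[
\mathsf d(X,Y):=\int\sup_{t\in[0,T]}|X_{0,t}(x)-Y_{0,t}(x)|\dd x,
\]
that is, we regard $X_{0,\cdot}-\id$ as an element of $L^1(\T^d;C([0,T];\R^d))$.

\subsection{Consistent schemes}
For $n\ge1$ we write $h:=T/n$, $t_k:=kh$ and $k(t):=\lfloor t/h\rfloor$. The dependence on $n$ is usually omitted.

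\begin{definition}\label{def_scheme}
A scheme consists, for every $n$, of a probability space, independent $\sigma$-algebras $\mathcal G_0,\dots,\mathcal G_{n-1}$, $\mathcal G_k$-measurable Gaussian vectors $\Delta_k$ in $\R^m$ with mean $0$ and covariance $h\,\Id$, and $\mathcal G_k$-measurable incompressible maps $\Psi_k$. We set
\[
X_0:=\id,\qquad X_{k+1}:=\Psi_k\circ X_k,\qquad R_k:=\Psi_k-\id-\sigma_i\Delta_k^i .
\]
The scheme is consistent with~\eqref{eq_SDE} if, as $n\to\infty$,
\begin{equation}\label{eq_cons}
\sum_k\tn{R_k}_2^2\to0,\qquad\sum_k\nor{\E R_k-\int_{t_k}^{t_{k+1}}B_t\dd t}_1\to0 .
\end{equation}
Two schemes are coupled if they differ only in the maps $\Psi_k$.
\end{definition}

When the $\Psi_k$ are deterministic and $m=0$, the second condition in~\eqref{eq_cons} is a discrete form of the zero variation condition of~\cite[proposition A.1]{RST}.

\section{Sobolev regularity with $p<2$ does not imply existence of a flow}\label{sec_example}

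We first show that the exponent in~\eqref{eq_H} cannot be lowered. The construction combines the sequence of finer and finer motions of Depauw~\cite{Depauw} with the mechanism of Tsirelson's equation~\cite{Tsirelson}. The third coordinate serves as a clock. A shear acting for a time $\tau$ needs a gradient of order $\tau^{-1/2}$ to have an effect, and such a gradient is cheap in $L^p$ exactly when $p<2$.

\begin{example}
Let $d:=3$, $m:=2$, $T:=1$ and $b:=e_3$. Fix $\chi\in C^\infty_c(1,2)$ with $\int\chi^2=1$, and set
\[
\chi_j(s):=2^{j/2}\chi(2^js),\qquad\lambda_j:=8^j,\qquad\eps_j:=\frac1{10j^2},\qquad\alpha_j:=\frac1{\eps_j\lambda_{j-1}} .
\]
Let $e^j:=e_1$ for odd $j$ and $e^j:=e_2$ for even $j$. For $x_3\in[0,1)$ define
\begin{align*}
\sigma_1(x)&:=\sum_{j\ge2}\alpha_j\chi_j(x_3)\cos(2\pi\lambda_j\,x\cdot e^{j+1})\,e^j,\\
\sigma_2(x)&:=\sum_{j\ge2}\alpha_j\chi_j(x_3)\sin(2\pi\lambda_j\,x\cdot e^{j+1})\,e^j,
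\end{align*}
and extend these fields periodically.

{\sc Claim 1}. The fields $\sigma_i$ are continuous, divergence-free, and belong to $W^{1,p}$ for every $p<2$. Moreover $B=e_3$.

The $j$-th terms are supported in the disjoint layers $\{2^{-j}<x_3<2^{1-j}\}$. There $|\sigma_i|\lesssim j^28^{-j}2^{j/2}$ and $|D\sigma_i|\lesssim j^22^{j/2}$. Hence $\nor{D\sigma_i}_p^p\lesssim\sum_jj^{2p}2^{j(p/2-1)}<\infty$. In the $j$-th layer both fields are parallel to $e^j$ and do not depend on $x\cdot e^j$. So their divergence and all the products $D\sigma_l\,\sigma_i$ vanish.

{\sc Claim 2}. Let $X$ be a strong solution of~\eqref{eq_SDE} starting at time $0$ from a point with $x_3=-t_*$, where $0\le t_*<1/2$. Let $Z_j\in\R^2$ consist of its first two coordinates at time $t_*+2^{1-j}$. Then for $j\ge2$
\begin{equation}\label{eq_rec}
Z_j=Z_{j+1}+\alpha_j\big(\xi^1_j\cos(2\pi\lambda_jZ_{j+1}\cdot e^{j+1})+\xi^2_j\sin(2\pi\lambda_jZ_{j+1}\cdot e^{j+1})\big)e^j,
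\end{equation}
where $\xi^i_j:=\int\chi_j(t-t_*)\dd W^i_t$ are independent standard Gaussian variables.

Indeed, the third coordinate of $X_t$ is $t-t_*$, and $X_t\cdot e^{j+1}$ stays constant while the $j$-th layer is crossed.

{\sc Claim 3}. For $J\ge3$, let $\tilde W$ be obtained from $W$ by replacing its increments in $[t_*,t_*+2^{1-J}]$ with independent ones. Let $\tilde Z_j$ be the functional $Z_j$ evaluated at $\tilde W$, and $\zeta_j:=Z_j-\tilde Z_j$. Then
\begin{equation}\label{eq_sep}
\Prob\Big(|\zeta_2|\ge\frac{\eps_1}{\pi\lambda_1}\Big)\ge\frac12 .
\end{equation}

Let $N$ be a real Gaussian variable with any mean, standard deviation at least $2$, and density $q$. Since $|\sin\pi u|\ge2\dist(u,\Z)$ and $\sum_{l\in\Z}q(u+l)\le1+\sup q\le2$, we have
\[
\Prob(|\sin\pi N|<\eps)\le2\eps .
\]
For $2\le j\le J$ put $N_j:=\lambda_{j-1}\zeta_j\cdot e^j$ and $G_j:=\{|\sin\pi N_j|\ge\eps_{j-1}\}$. Conditionally on $(W,\tilde W)$ up to time $t_*+2^{-j}$, the variable $N_j$ is Gaussian by~\eqref{eq_rec}. For $j=J$ the two noises are independent, and its standard deviation is $\sqrt2/\eps_J\ge2$. For $j<J$ the two noises coincide, and its standard deviation is $2|\sin\pi N_{j+1}|/\eps_j$, which is at least $2$ on $G_{j+1}$. Therefore
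\[
\Prob(G_2^c)\le\Prob(G_J^c)+\sum_{j=2}^{J-1}\Prob(G_j^c\cap G_{j+1})\le2\sum_{j\ge1}\eps_j<\frac12,
\]
and~\eqref{eq_sep} follows.

{\sc Claim 4}. No strong solution starts from a point with $x_3\in(-1/2,0]$. In particular, there is no regular stochastic flow.

As $J\to\infty$, the paths $\tilde W$ converge uniformly to $W$ in probability, and they all have the same law. Every measurable functional of $W$ is a limit in probability of continuous ones. Hence $\zeta_2\to0$ in probability, which contradicts~\eqref{eq_sep}.
\end{example}

\section{Existence, approximation and support of regular stochastic flows for Sobolev vector fields}

We now turn to the positive results, under assumption~\eqref{eq_H}. Each of them is obtained by checking~\eqref{eq_cons} for a suitable scheme and then applying Proposition~\ref{prop_main}, which says that two coupled consistent schemes satisfy $\tn{\max_k|X_k-X'_k|}_1\to0$.

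\begin{theorem}\label{thm_flow}
Equation~\eqref{eq_SDE} has a regular stochastic flow $X$. It is unique: for every $s$, the trajectories of two such flows issuing at time $s$ coincide $\bP$-a.e. Moreover, let $(\sigma^n,b^n)$ satisfy~\eqref{eq_H} and
\begin{equation}\label{eq_approx}
\begin{gathered}
\sup_n\big(\nor{\sigma^n}_{L^\infty}+\nor{b^n}_{L^\infty}\big)<\infty,\\
\sigma^n_i\to\sigma_i\text{ in }W^{1,2},\qquad b^n\to b\text{ in }L^1((0,T)\times\T^d).
\end{gathered}
\end{equation}
Then the corresponding flows satisfy $\E\,\mathsf d(X^n,X)\to0$.
\end{theorem}

\begin{proof}
\emph{Step 1: Comparison of flows.}
Let $X^n$ and $Y^n$ be regular stochastic flows for two sequences of coefficients satisfying~\eqref{eq_approx}. By Lemma~\ref{lm_flowscheme} below, the maps $X^n_{t_k,t_{k+1}}$ and $Y^n_{t_k,t_{k+1}}$ form coupled consistent schemes. Proposition~\ref{prop_main} compares the two flows at the times $t_k$, and~\eqref{eq_osc2} controls them in between. This gives
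\begin{equation}\label{eq_compare}
\E\,\mathsf d(X^n,Y^n)\to0 .
\end{equation}
The same argument works with any initial time $s$ in place of $0$. Constant sequences give uniqueness. The last assertion of the theorem also follows from~\eqref{eq_compare}, once existence is known.

\emph{Step 2: Existence.}
Let $X^\delta$ be the classical flow for the mollified coefficients $(\sigma^\delta,b^\delta)$. These satisfy~\eqref{eq_approx} along every sequence $\delta\to0$. By Step~1, for every $s$ the family $X^\delta_{s,\cdot}-\id$ is Cauchy in $L^1(\bP;C([s,T];\R^d))$. Let $X_{s,\cdot}-\id$ be its limit.

Clearly $X_{s,t}$ is $\mathcal F_{s,t}$-measurable. It is incompressible, as one sees by passing to the limit in $\int\varphi\circ X^\delta_{s,t}=\int\varphi$ for a countable dense set of $\varphi\in C(\T^d)$. Next,
\[
\tn{X^\delta_{s,t}\circ X^\delta_{r,s}-X_{s,t}\circ X^\delta_{r,s}}_1=\tn{X^\delta_{s,t}-X_{s,t}}_1\to0,
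\]
while $X_{s,t}\circ X^\delta_{r,s}\to X_{s,t}\circ X_{r,s}$ by Lemma~\ref{lm_comp} with $g:=X_{s,t}-\id$. This proves the composition property.

By the same lemma, $\sigma_i^\delta\circ X^\delta_{s,r}\to\sigma_i\circ X_{s,r}$ in $L^2(\mathrm{d}r\otimes\bP)$. The It\^o drifts of the mollified equations converge to $B$ in $L^1$, so their compositions with $X^\delta_{s,r}$ converge to $B_r\circ X_{s,r}$ in $L^1(\mathrm{d}r\otimes\bP)$. Hence the integral equation passes to the limit.
\end{proof}

We next consider approximations of the noise. Let $\Lambda\colon C([0,1];\R^m)\to W^{1,1}(0,1;\R^m)$ be a Borel map such that, under the Wiener measure,
\[
\Lambda(w)_0=0\ \text{ and }\ \Lambda(w)_1=w_1\ \text{ a.s.},\qquad\ell(w):=\int_0^1|\dot\Lambda(w)_r|\dd r\in L^4 .
\]
With $w^k_r:=h^{-1/2}(W_{t_k+rh}-W_{t_k})$, define
\begin{equation}\label{eq_interp}
W^n_{t_k+rh}:=W_{t_k}+\sqrt h\,\Lambda(w^k)_r\quad(0\le r\le1),\qquad\Gamma_{ij}:=\E\int_0^1\Lambda^i\dd\Lambda^j .
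\end{equation}
Integration by parts gives $\Gamma+\Gamma^{\mathsf T}=\Id$. The polygonal interpolation corresponds to $\Lambda(w)_r=rw_1$, and then $\Gamma=\frac12\Id$.

\begin{theorem}\label{thm_WZ}
Let $W^n$ and $\Gamma$ be as in~\eqref{eq_interp}, and let $X$ be the regular stochastic flow for~\eqref{eq_SDE}. Then
\[
\E\,\mathsf d\big(F^{\dot W^n},X\big)\to0 .
\]
In particular, the regular Lagrangian flows driven by the polygonal interpolations of $W$ converge to the flow of the Stratonovich equation~\eqref{eq_strat}.
\end{theorem}

\begin{proof}
We check that the maps $\Psi_k:=F^{\dot W^n}_{t_k,t_{k+1}}$ form a consistent scheme, with $\mathcal G_k:=\mathcal F_{t_k,t_{k+1}}$ and $\Delta_k:=W_{t_{k+1}}-W_{t_k}$. Fix $k$ and $\omega$. For $t\in[t_k,t_{k+1}]$ write
\[
Y_t:=F^{\dot W^n}_{t_k,t},\qquad U_t:=W^n_t-W_{t_k},\qquad\ell:=\ell(w^k).
\]
The path $U$ has length $\sqrt h\,\ell$, and therefore
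\begin{equation}\label{eq_disp}
\nor{Y_t-\id}_\infty\le\delta:=C\sqrt h\,(1+\ell).
\end{equation}

\emph{Step 1: First order expansion.}
The differential equation gives
\begin{equation}\label{eq_first}
Y_t-\id-\sigma_iU^i_t=\int_{t_k}^tb_r\circ Y_r\dd r+\int_{t_k}^t(\sigma_j\circ Y_r-\sigma_j)\dd U^j_r .
\end{equation}
By~\eqref{eq_incr} and~\eqref{eq_disp},
\begin{equation}\label{eq_first2}
\nor{Y_t-\id-\sigma_iU^i_t}_2\lesssim h+\delta\sqrt h\,\ell\lesssim h(1+\ell^2).
\end{equation}
Since $\ell\in L^4$, we get $\tn{R_k}_2^2\lesssim h^2$. This is the first condition in~\eqref{eq_cons}.

\emph{Step 2: Second order expansion.}
Apply Lemma~\ref{lm_taylor} to the deterministic map $Y_t$, and then use~\eqref{eq_first2} and $D\sigma_j\in L^2$. We obtain
\[
\nor{\sigma_j\circ Y_t-\sigma_j-D\sigma_j\,\sigma_i\,U^i_t}_1\lesssim\delta\,\vartheta(\delta)+h(1+\ell^2),
\]
where $\vartheta$ is bounded and $\vartheta(0+)=0$. We insert this into~\eqref{eq_first} with $t=t_{k+1}$ and take expectations. Since $\E\int U^i\dd U^j=h\Gamma_{ij}$,
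\begin{align*}
\nor{\E R_k-\int_{t_k}^{t_{k+1}}B_t\dd t}_1&\lesssim\int_{t_k}^{t_{k+1}}\tn{b_t\circ Y_t-b_t}_1\dd t\\
&\quad+h\,\E\big[\ell(1+\ell)\,\vartheta\big(C\sqrt h(1+\ell)\big)\big]+h^{3/2}.
\end{align*}
The last two terms do not depend on $k$, and they are $o(h)$ by dominated convergence. The sum over $k$ of the first terms tends to zero by Lemma~\ref{lm_comp} and dominated convergence in $t$, because $\tn{Y_t-\id}_1\lesssim\sqrt h$. So the scheme is consistent.

\emph{Step 3: Conclusion.}
We compare this scheme with $X_{t_k,t_{k+1}}$ by means of Proposition~\ref{prop_main}. Between the times $t_k$, the flow $X$ is controlled by~\eqref{eq_osc2}. The flow $F^{\dot W^n}$ is controlled by~\eqref{eq_disp}, since
\[
\sqrt h\,\E\max_k\ell(w^k)\le\sqrt h\,(n\,\E\ell^4)^{1/4}\to0 .\qedhere
\]
\end{proof}

The same criterion, applied under a change of probability, identifies the support.

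\begin{theorem}\label{thm_support}
Let $X$ be the regular stochastic flow for~\eqref{eq_strat}. The support of its law, with respect to $\mathsf d$, is the closure of $\{F^v\colon v\in L^\infty(0,T;\R^m)\}$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm_WZ}, the support is contained in this closure. For the converse, fix $v\in L^\infty(0,T;\R^m)$; constants may now depend on $v$. It suffices to find probabilities $\Q_n\ll\Prob$ such that
\begin{equation}\label{eq_goal}
\E_{\Q_n}\mathsf d(X,F^v)\to0 .
\end{equation}
Let $\Psi_k:=X_{t_k,t_{k+1}}$, and for $t\in[t_k,t_{k+1}]$ let $U_t:=W_t-W_{t_k}$, so that $\Delta_k=U_{t_{k+1}}$.

\emph{Step 1: Expansion of the flow.}
Set
\[
u^j_t:=\sigma_j\circ X_{t_k,t}-\sigma_j-D\sigma_j\,\sigma_i\,U^i_t .
\]
By~\eqref{eq_freeze} and the It\^o isometry, $\tn{X_{t_k,t}-\id-\sigma_iU^i_t}_2=o(\sqrt h)$. Together with Lemma~\ref{lm_taylor} and~\eqref{eq_sqrt}, this gives
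\begin{equation}\label{eq_u}
\tn{u^j_t}_1=o(\sqrt h)\qquad\text{uniformly in $k$ and $t$.}
\end{equation}
With all the integrals taken over $[t_k,t_{k+1}]$, we have
\begin{equation}\label{eq_exp}
\Psi_k-\id=\sigma_i\Delta^i_k+D\sigma_j\,\sigma_i\int U^i\dd W^j+\int u^j\dd W^j+\int B_t\circ X_{t_k,t}\dd t .
\end{equation}

\emph{Step 2: Change of probability.}
Fix $\kappa\in(0,1)$. Choose a smooth even function $\psi\ge0$, supported in the ball of radius $\kappa$ of $\R^m$, with unit integral against the standard Gaussian measure. Put $a_k:=\int_{t_k}^{t_{k+1}}v\dd t$ and
\[
\psi_k(\xi):=\psi\Big(\xi-\frac{a_k}{\sqrt h}\Big)\exp\Big(\frac{a_k\cdot\xi}{\sqrt h}-\frac{|a_k|^2}{2h}\Big),\qquad\Q:=\prod_k\psi_k\Big(\frac{\Delta_k}{\sqrt h}\Big)\,\Prob .
\]
The $C^1$ norms of the $\psi_k$ are bounded by a constant $C_\kappa$ independent of $k$ and $n$. Each factor has expectation one. So $\Q$ is a probability under which the $\sigma$-algebras $\mathcal F_{t_k,t_{k+1}}$ remain independent, and
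\begin{equation}\label{eq_Qmom}
\E_\Q\Delta_k=a_k,\qquad\E_\Q|\Delta_k|^2\lesssim\kappa^2h+h^2 .
\end{equation}
Since $\sum_k\tn{R_k}_2^2\to0$ under $\Prob$, it follows that
\begin{equation}\label{eq_Q1}
\limsup_{n\to\infty}\sum_k\E_\Q\nor{\Psi_k-\id}_2^2\lesssim\kappa^2 .
\end{equation}

\emph{Step 3: The mean displacement under $\Q$.}
We take the expectation of each term of~\eqref{eq_exp}. The L\'evy area changes sign under time reversal of the increments, which preserves $\Delta_k$. Hence
\[
\E\Big[\int U^i\dd W^j\,\Big|\,\Delta_k\Big]=\tfrac12\big(\Delta^i_k\Delta^j_k-h\delta_{ij}\big).
\]
The term with $h\delta_{ij}$ cancels the It\^o correction in $B$, and the other one is estimated by~\eqref{eq_Qmom}. For a.e.\ $x$ the process $u^j(x)$ is adapted and square integrable, so Gaussian integration by parts~\cite[section 1.3]{Nualart} gives
\[
\E_\Q\int u^j\dd W^j=\frac1{\sqrt h}\,\E\Big[\partial_j\psi_k\Big(\frac{\Delta_k}{\sqrt h}\Big)\int u^j_t\dd t\Big].
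\]
By~\eqref{eq_u}, the $L^1(\T^d)$ norm of this term is at most $C_\kappa\,o(h)$. Finally, by~\eqref{eq_freeze}, replacing $B_t\circ X_{t_k,t}$ with $B_t$ produces errors whose sum over $k$ is at most $C_\kappa\,o(1)$. Altogether,
\begin{equation}\label{eq_Q2}
\limsup_{n\to\infty}\sum_k\nor{\E_\Q(\Psi_k-\id)-\int_{t_k}^{t_{k+1}}(b_t+v^i_t\sigma_i)\dd t}_1\lesssim\kappa^2 .
\end{equation}

\emph{Step 4: Conclusion.}
Let $\kappa=\kappa_n\to0$ so slowly that the sums in~\eqref{eq_Q1} and~\eqref{eq_Q2} tend to zero and $C_{\kappa_n}h\to0$. Call $\Q_n$ the corresponding probability. Under $\Q_n$, the maps $\Psi_k$ form a scheme consistent with the equation that has no noise and drift $b+v^i\sigma_i$. This drift satisfies~\eqref{eq_H}. The deterministic maps $F^v_{t_k,t_{k+1}}$ are consistent with the same equation, by Lemma~\ref{lm_flowscheme} with $m=0$. Proposition~\ref{prop_main} gives
\[
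\E_{\Q_n}\int\max_k|X_{0,t_k}-F^v_{0,t_k}|\to0 .
\]
Under $\Q_n$, the moments in~\eqref{eq_osc1} increase at most by the factor $C_{\kappa_n}$. So~\eqref{eq_osc2} holds under $\Q_n$ with $C_{\kappa_n}h$ in place of $h$. The trajectories of $F^v$ are uniformly Lipschitz, and~\eqref{eq_goal} follows.
\end{proof}

\begin{remark}
The three theorems apply to vector fields on $\R^d$ supported in a fixed compact set, since these can be regarded as fields on a large torus.
\end{remark}

It remains to verify that stochastic flows are themselves consistent schemes. The argument does not rely on Proposition~\ref{prop_main}.

\begin{lemma}\label{lm_flowscheme}
Let $(\sigma^n,b^n)$ satisfy~\eqref{eq_H} and~\eqref{eq_approx}. Let $B^n$ be their It\^o drifts and let $X^n$ be regular stochastic flows for them. Then the maps $\Psi_k:=X^n_{t_k,t_{k+1}}$, with $\mathcal G_k:=\mathcal F_{t_k,t_{k+1}}$ and $\Delta_k:=W_{t_{k+1}}-W_{t_k}$, form a scheme consistent with~\eqref{eq_SDE}. Moreover, writing $Y_t:=X^n_{t_{k(t)},t}$, one has
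\begin{gather}
\tn{Y_t-\id}_2\lesssim\sqrt h,\label{eq_sqrt}\\
\sup_t\tn{\sigma^n_i\circ Y_t-\sigma_i}_2\to0,\qquad\int_0^T\tn{B^n_t\circ Y_t-B_t}_1\dd t\to0,\label{eq_freeze}\\
\tn{\sup_t\big|X^n_{0,t}-X^n_{0,t_{k(t)}}\big|}_1\lesssim h^{1/4}.\label{eq_osc2}
\end{gather}
\end{lemma}

\begin{proof}
The drifts $B^n$ are bounded in $L^\infty(0,T;L^2)$ and converge to $B$ in $L^1$. Let $O_k'$ and $O_k''$ be the suprema, over $t\in[t_k,t_{k+1}]$, of the moduli of the stochastic integral and of the drift integral in the equation for $X^n_{t_k,t}$. The Burkholder inequality and incompressibility give
\begin{equation}\label{eq_osc1}
\tn{O_k'}_4^4\lesssim h^2,\qquad\tn{O''_k}_2^2\lesssim h^2 .
\end{equation}
This implies~\eqref{eq_sqrt}. By the composition property, the left side of~\eqref{eq_osc2} is at most
\[
\Big(\sum_k\tn{O_k'}_4^4\Big)^{1/4}+\Big(\sum_k\tn{O_k''}_2^2\Big)^{1/2}\lesssim h^{1/4}.
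\]
Next, $\tn{\sigma^n_i\circ Y_t-\sigma_i}_2\le\nor{\sigma^n_i-\sigma_i}_2+\tn{\sigma_i\circ Y_t-\sigma_i}_2$, and similarly for the drift. So~\eqref{eq_freeze} follows from~\eqref{eq_sqrt}, Lemma~\ref{lm_comp} and dominated convergence in $t$. Finally,
\[
R_k=\int_{t_k}^{t_{k+1}}(\sigma^n_i\circ Y_t-\sigma_i)\dd W^i_t+\int_{t_k}^{t_{k+1}}B^n_t\circ Y_t\dd t .
\]
Both conditions in~\eqref{eq_cons} now follow from~\eqref{eq_freeze}, \eqref{eq_osc1} and the It\^o isometry.
\end{proof}

\appendix

\section{Convergence of consistent schemes}

This appendix contains the criterion on which all our positive results depend. Assumption~\eqref{eq_H} is in force.

\begin{proposition}\label{prop_main}
Let $(\Psi_k)$ and $(\Psi'_k)$ be coupled schemes, both consistent with~\eqref{eq_SDE}. Then
\[
\tn{\max_{0\le k\le n}|X_k-X'_k|}_1\to0\qquad\text{as }n\to\infty .
\]
\end{proposition}

We first show that the limit law does not depend on the scheme. Step~4 of the proof is the argument of~\cite{LBL}, which we include because $\Gamma$ need not be symmetric.

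\begin{lemma}\label{lm_law}
For every $f\in L^\infty(\T^d)$, $\varphi\in C(\T^d)$ and $t\in[0,T]$, the limit
\[
\lim_{n\to\infty}\E\int f\,\varphi\circ X_{k(t)}
\]
exists and has the same value for all consistent schemes.
\end{lemma}

\begin{proof}
Define $\rho_k$ by $\int\rho_k\varphi=\E\int f\,\varphi\circ X_k$. Incompressibility gives $|\rho_k|\le\nor f_\infty$. Since $\Psi_k$ is independent of $X_k$,
\begin{equation}\label{eq_markov}
\int\rho_{k+1}\varphi=\E\int\rho_k\,\varphi\circ\Psi_k\qquad\text{for all }\varphi\in L^1(\T^d).
\end{equation}

\emph{Step 1: Expansion of test functions.}
For $\varphi\in C^3(\T^d)$, let $N_k:=\sigma_i\Delta^i_k$ and
\[
r_k:=\varphi\circ\Psi_k-\varphi-\Delta_k^i\,\sigma_i\varphi .
\]
Since $\Psi_k=\id+N_k+R_k$, Taylor's formula gives
\begin{gather*}
|r_k|\lesssim\nor\varphi_{C^3}\big(|R_k|+|N_k|^2\big),\\
\big|r_k-\nabla\varphi\cdot R_k-\tfrac12D^2\varphi(N_k,N_k)\big|\lesssim\nor\varphi_{C^3}\big(|R_k|^2+|R_k||N_k|+|N_k|^3\big).
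\end{gather*}
We have $\tn{N_k}_4\lesssim\sqrt h$ and $\sum_k\sqrt h\tn{R_k}_2\le(T\sum_k\tn{R_k}_2^2)^{1/2}$. So~\eqref{eq_cons} implies
\begin{equation}\label{eq_r}
\sum_k\tn{r_k}_2^2\to0,\qquad\sum_k\nor{\E r_k-\int_{t_k}^{t_{k+1}}L_t\varphi\dd t}_1\to0 .
\end{equation}
This remains true if $\varphi$ depends on $k$ and $n$, as long as it stays bounded in $C^3$.

\emph{Step 2: The limit equation.}
By~\eqref{eq_markov} and~\eqref{eq_r}, uniformly in $k$,
\[
\int\rho_k\varphi=\int f\varphi+\int_0^{t_k}\!\!\int\rho_{k(s)}L_s\varphi\dd s+o(1).
\]
Pass to a subsequence along which $\rho_{k(\cdot)}$ converges weakly$^*$ in $L^\infty((0,T)\times\T^d)$. The above identity shows that $\rho_{k(t)}$ then converges weakly$^*$ for every $t$, to a function $\rho_t$ such that
\begin{equation}\label{eq_FP}
\int\rho_t\varphi=\int f\varphi+\int_0^t\!\!\int\rho_sL_s\varphi\dd s\qquad\text{for all }\varphi\in C^3(\T^d).
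\end{equation}

\emph{Step 3: The limit has finite energy.}
Use incompressibility and~\eqref{eq_markov} with $\varphi=\rho_{k+1}$. This gives
\[
\tn{\rho_k-\rho_{k+1}\circ\Psi_k}_2^2=\nor{\rho_k}_2^2-\nor{\rho_{k+1}}_2^2,
\]
so the sum of these quantities is at most $\nor f_2^2$. The integral $\int(\rho_{k+1}\varphi)\circ\Psi_k$ is deterministic and $\E\Delta_k=0$. Therefore, for each $i$,
\[
\E\Big[\Delta^i_k\int(\rho_k-\rho_{k+1}\circ\Psi_k)\,\varphi\circ\Psi_k\Big]=h\int\rho_k\,\sigma_i\varphi+\E\Big[\Delta^i_k\int\rho_kr_k\Big].
\]
The modulus of the left side is at most $\tn{\rho_k-\rho_{k+1}\circ\Psi_k}_2\sqrt h\nor\varphi_2$. That of the last term is at most $\nor f_\infty\sqrt h\tn{r_k}_2$. Take $\varphi=\phi(t_k,\cdot)$ with $\phi\in C^\infty([0,T]\times\T^d)$, sum over $k$ and pass to the limit using~\eqref{eq_r}. We obtain
\[
\Big|\int_0^T\!\!\int\rho\,\sigma_i\phi\dd t\Big|\le\nor f_2\nor\phi_{L^2((0,T)\times\T^d)} .
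\]
This means that $\div(\sigma_i\rho)\in L^2((0,T)\times\T^d)$.

\emph{Step 4: Uniqueness of finite energy solutions.}
Let now $\rho$ be the difference of two limits, possibly coming from different schemes, and set $g_i:=\div(\sigma_i\rho)\in L^2$. Since $\sigma_j\varphi\in W^{1,2}$, equation~\eqref{eq_FP} becomes
\begin{equation}\label{eq_FPweak}
\frac{\mathrm d}{\mathrm dt}\int\rho\,\varphi=\int\rho\,b\varphi-\Gamma_{ij}\int g_i\,\sigma_j\varphi ,
\end{equation}
with zero initial datum. Consequently,
\[
\frac12\nor{\rho^\delta_t}_2^2=-\int_0^t\!\!\int\rho^\delta\,(\div(b\rho))^\delta\dd s-\Gamma_{ij}\int_0^t\!\!\int g_i\,\sigma_j(\eta_\delta*\eta_\delta*\rho)\dd s .
\]
We use the commutator lemma~\cite[lemma II.1]{DL}. It states that, if $V\in W^{1,p}$ is divergence-free, $p<\infty$ and $u\in L^\infty$, then $Vu^\delta-(\div(Vu))^\delta$ tends to zero in $L^p$, and its norm is at most $C\nor{DV}_p\nor u_\infty$.

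With $V=b_s$ and $p=1$, the lemma shows that the first integral tends to zero, because $\int\rho^\delta\,b\rho^\delta=0$. With $V=\sigma_j$, $p=2$ and the mollifier $\eta*\eta$, it shows that $\sigma_j(\eta_\delta*\eta_\delta*\rho)\to g_j$ in $L^2$. Hence
\[
\nor{\rho_t}_2^2=-2\Gamma_{ij}\int_0^t\!\!\int g_ig_j\dd s=-\sum_i\int_0^t\nor{g_i}_2^2\dd s\le0 .
\]
So all the subsequential limits coincide.
\end{proof}

We next estimate the separation of two trajectories. On $\T^{2d}$ consider the doubled fields
\[
\hat\sigma_i(x,y):=(\sigma_i(x),\sigma_i(y)),\qquad\hat b_t(x,y):=(b_t(x),b_t(y)).
\]
They satisfy~\eqref{eq_H}, and their It\^o drift is $(B_t(x),B_t(y))$. For $0<\eps<1/4$, let $K_\eps:=(1-\eps)\eta_\eps+\eps$, regarded as a smooth positive probability density on $\T^d$.

\begin{lemma}\label{lm_entropy}
Let $X^\delta$ be the classical flow for $(\sigma^\delta,b^\delta)$. Then
\[
\mu(\eps):=\sup_{\delta>0}\ \sup_{t\in[0,T]}\E\iint K_\eps(x-y)\dist\big(X^\delta_{0,t}(x),X^\delta_{0,t}(y)\big)\dd x\dd y
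\]
tends to zero as $\eps\to0$.
\end{lemma}

\begin{proof}
Fix $\delta$, and let $\hat\sigma_i$, $\hat b$ now denote the doubled mollified fields. No constant below depends on $\delta$. Let $q_t$ be the density of $(X^\delta_{0,t}(x),X^\delta_{0,t}(y))$ when $(x,y)$ has density $q_0(x,y):=K_\eps(x-y)$ and is independent of $W$. Thus $q_t$ is the expectation of $q_0$ composed with the inverse of the doubled flow. It is smooth in space, Lipschitz in time, and at least $\eps$. By incompressibility, \emph{both its marginals are equal to $\mathcal L^d$}. As in~\eqref{eq_FPweak}, for every Lipschitz function $\varphi$ on $\T^{2d}$,
\begin{equation}\label{eq_two}
\int\varphi\,\partial_tq=\int q\,\hat b\varphi-\Gamma_{ij}\int(\hat\sigma_iq)(\hat\sigma_j\varphi).
\end{equation}

\emph{Step 1: Dissipation of entropy.}
Let $I(t):=\sum_i\int|\hat\sigma_iq_t|^2/q_t$. The choice $\varphi=1+\log q_t$ in~\eqref{eq_two} gives
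\[
\frac{\mathrm d}{\mathrm dt}\int q_t\log q_t=-\frac12I(t).
\]
The entropy is nonnegative by Jensen's inequality, and $q_0\lesssim\eps^{-d}$. Therefore
\begin{equation}\label{eq_fisher}
\int_0^TI(t)\dd t\le2\int q_0\log q_0\lesssim|\log\eps| .
\end{equation}

\emph{Step 2: The logarithmic moment.}
Let
\[
\Phi(x,y):=\log\Big(1+\frac{\dist(x,y)}\eps\Big),\qquad M(t):=\int q_t\Phi,
\]
so that $M(0)\lesssim1$. By~\eqref{eq_max},
\[
|\hat\sigma_j\Phi|\le\frac{|\sigma^\delta_j(x)-\sigma^\delta_j(y)|}{\eps+\dist(x,y)}\lesssim|D\sigma^\delta_j|^*(x)+|D\sigma^\delta_j|^*(y).
\]
In view of the marginals of $q_t$, this gives $\int q_t|\hat\sigma_j\Phi|^2\lesssim\nor{D\sigma_j}_2^2$. By the Cauchy--Schwarz inequality and~\eqref{eq_fisher},
\begin{equation}\label{eq_noise}
\int_0^T\Big|\Gamma_{ij}\int(\hat\sigma_iq_t)(\hat\sigma_j\Phi)\Big|\dd t\lesssim\int_0^T\sqrt{I(t)}\dd t\lesssim\sqrt{|\log\eps|} .
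\end{equation}

For the drift, fix $\gamma>0$ and write $b^\delta=(b^\gamma)^\delta+(b-b^\gamma)^\delta$. The first field has Lipschitz constant $\lesssim1/\gamma$. To the second one we apply Lemma~\ref{lm_W11}. Using the marginals again,
\begin{equation}\label{eq_drift}
\int_0^T\!\!\int q_t|\hat b\Phi|\dd t\lesssim\frac1\gamma+\beta(\gamma)|\log\eps|,\qquad\beta(\gamma):=\int_0^T\nor{Db_t-Db^\gamma_t}_1\dd t .
\end{equation}
By~\eqref{eq_two}, \eqref{eq_noise} and~\eqref{eq_drift},
\[
\sup_tM(t)\lesssim1+\frac1\gamma+\sqrt{|\log\eps|}+\beta(\gamma)|\log\eps| .
\]

\emph{Step 3: Conclusion.}
For every $a>0$, Chebyshev's inequality gives
\[
\int q_t\dist\le a+\frac{\sqrt d\,M(t)}{\log(1+a/\eps)} .
\]
Hence $\limsup_{\eps\to0}\mu(\eps)\lesssim a+\beta(\gamma)$. We let $a\to0$ and $\gamma\to0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_main}]
\emph{Step 1: Convergence at a fixed time.}
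Since the schemes are coupled, the maps $(x,y)\mapsto(\Psi_k(x),\Psi'_k(y))$ form a scheme on $\T^{2d}$. It is consistent with the doubled equation. By Lemma~\ref{lm_law} on $\T^{2d}$, the limit
\[
\lim_{n\to\infty}\E\iint K_\eps(x-y)\dist\big(X_{k(t)}(x),X'_{k(t)}(y)\big)\dd x\dd y
\]
exists and does not depend on the pair of coupled consistent schemes. By Lemma~\ref{lm_flowscheme}, we may compute it by taking both schemes equal to $X^\delta_{t_k,t_{k+1}}$ with $\delta=1/n$. So this limit is at most $\mu(\eps)$. The same bound holds for the pair $(\Psi',\Psi')$. Now integrate the triangle inequality
\[
\dist(X_k(x),X'_k(x))\le\dist(X_k(x),X'_k(y))+\dist(X'_k(x),X'_k(y))
\]
against $K_\eps(x-y)$. We get $\limsup_n\tn{\dist(X_{k(t)},X'_{k(t)})}_1\le2\mu(\eps)$. By Lemma~\ref{lm_entropy},
\begin{equation}\label{eq_fixed}
\tn{\dist\big(X_{k(t)},X'_{k(t)}\big)}_1\to0\qquad\text{for every }t\in[0,T].
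\end{equation}

\emph{Step 2: Uniform convergence.}
Summing the increments, we write
\begin{align*}
X_k=\id&+\sum_{l<k}\sigma_i(X_l)\Delta^i_l+\int_0^{t_k}B_t(X_{k(t)})\dd t\\
&+\sum_{l<k}(R_l-\E R_l)\circ X_l+\sum_{l<k}\Big(\E R_l-\int_{t_l}^{t_{l+1}}B_t\dd t\Big)\circ X_l .
\end{align*}
By independence, the first sum in each line is a martingale under $\bP$. By Doob's inequality, incompressibility and~\eqref{eq_cons}, the maximum over $k$ of the modulus of the second line tends to zero in $L^1(\bP)$. The same holds for $X'$. Subtracting the two expansions and using Doob's inequality once more, we find
\begin{align*}
\tn{\max_k|X_k-X'_k|}_1&\lesssim\sum_i\Big(\int_0^T\tn{\sigma_i\circ X_{k(t)}-\sigma_i\circ X'_{k(t)}}_2^2\dd t\Big)^{1/2}\\
&\quad+\int_0^T\tn{B_t\circ X_{k(t)}-B_t\circ X'_{k(t)}}_1\dd t+o(1).
\end{align*}
The right side tends to zero by~\eqref{eq_fixed}, Lemma~\ref{lm_comp} and dominated convergence.
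\end{proof}

\section{Auxiliary lemmata}

Composition with incompressible maps is continuous in the following sense.

\begin{lemma}\label{lm_comp}
Let $1\le p<\infty$ and $g\in L^p(\bP)$. There is a nondecreasing function $\theta$ with $\theta(0+)=0$ and $\theta\le2\tn g_p$ such that
\[
\tn{g\circ Y-g\circ Z}_p\le\theta\big(\tn{\dist(Y,Z)}_1\big)
\]
for all incompressible maps $Y$, $Z$. If $g$ is deterministic, then $\theta$ does not depend on the probability space.
\end{lemma}

\begin{proof}
Let $g'$ be Lipschitz in $x$, uniformly in $\omega$. Since $\dist\le\sqrt d$,
\[
\tn{g\circ Y-g\circ Z}_p\le2\tn{g-g'}_p+\sqrt d\,\operatorname{Lip}(g')\tn{\dist(Y,Z)}_1^{1/p}.
\]
Such functions $g'$ are dense in $L^p(\bP)$, and we take the infimum over them. For deterministic $g$ we use only deterministic $g'$.
\end{proof}

The next lemma is a form of the estimate of Taylor remainders in~\cite[proof of theorem 4.1, step 5]{RST}.

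\begin{lemma}\label{lm_taylor}
For $g\in W^{1,2}(\T^d)$ there is a bounded nondecreasing function $\vartheta$ with $\vartheta(0+)=0$ and with the following property. On any probability space, every incompressible map $Y$ with $\tn{Y-\id}_2\le\delta$ satisfies
\[
\tn{g\circ Y-g-Dg\,(Y-\id)}_1\le\delta\,\vartheta(\delta).
\]
\end{lemma}

\begin{proof}
For a smooth function $g'$ in place of $g$, the left side is at most $\nor{D^2g'}_\infty\delta^2$. For $g-g'$ in place of $g$, it is at most $C\delta\nor{Dg-Dg'}_2$, by~\eqref{eq_max}, the Cauchy--Schwarz inequality and incompressibility. So we may take
\[
\vartheta(\delta):=\inf_{g'\in C^\infty(\T^d)}\big(\delta\nor{D^2g'}_\infty+C\nor{Dg-Dg'}_2\big).\qedhere
\]
\end{proof}

Finally, we recall the substitute for~\eqref{eq_max} in $W^{1,1}$, used in this way in~\cite{Jabin,CJ}.

\begin{lemma}\label{lm_W11}
Let $g\in C^1(\T^d)$ and $0<\eps<1/4$. There is a function $G\ge0$ with $\nor G_1\lesssim|\log\eps|\nor{Dg}_1$ such that
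\[
|g(x)-g(y)|\le\big(\eps+\dist(x,y)\big)\big(G(x)+G(y)\big)\qquad\text{for all }x,y .
\]
\end{lemma}

\begin{proof}
Choose representatives with $|x-y|=\dist(x,y)=:r>0$. Let $\bar g$ be the mean of $g$ over the ball of radius $r$ centered at $(x+y)/2$. By~\cite[lemma 7.16]{GT},
\[
\frac{|g(x)-\bar g|}{\eps+r}\lesssim\frac1{\eps+r}\int_{|z|\le2r}\frac{|Dg(x+z)|}{|z|^{d-1}}\dd z\lesssim\int_{|z|\le2\sqrt d}\frac{|Dg(x+z)|}{|z|^{d-1}(\eps+|z|)}\dd z,
\]
and likewise for $y$. We take for $G(x)$ a suitable multiple of the last integral. The integral of its kernel is $\lesssim|\log\eps|$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ambrosio} L.~Ambrosio. Transport equation and Cauchy problem for $BV$ vector fields. \emph{Invent. Math.}, 158:227--260, 2004.

\bibitem{BT} S.~Bianchini and L.~Talamini. Rough vector fields with vanishing Lie brackets. arXiv:2611.24175, 2026.

\bibitem{BH} B.~Bojarski and P.~Haj{\l}asz. Pointwise inequalities for Sobolev functions and some applications. \emph{Studia Math.}, 106:77--92, 1993.

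\bibitem{BFM} Z.~Brze\'zniak, F.~Flandoli, and M.~Maurelli. Existence and uniqueness for stochastic 2D Euler flows with bounded vorticity. \emph{Arch. Ration. Mech. Anal.}, 221:107--142, 2016.

\bibitem{CJ} N.~Champagnat and P.-E. Jabin. Strong solutions to stochastic differential equations with rough coefficients. \emph{Ann. Probab.}, 46:1498--1541, 2018.

\bibitem{CT} M.~Colombo and R.~Tione. On the commutativity of flows of rough vector fields. arXiv:2011.08133, 2020.

\bibitem{CDL} G.~Crippa and C.~De~Lellis. Estimates and regularity results for the DiPerna--Lions flow. \emph{J. Reine Angew. Math.}, 616:15--46, 2008.

\bibitem{Depauw} N.~Depauw. Non unicit\'e des solutions born\'ees pour un champ de vecteurs $BV$ en dehors d'un hyperplan. \emph{C. R. Math. Acad. Sci. Paris}, 337:249--252, 2003.

\bibitem{DL} R.~J. DiPerna and P.-L. Lions. Ordinary differential equations, transport theory and Sobolev spaces. \emph{Invent. Math.}, 98:511--547, 1989.

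\bibitem{FLT} S.~Fang, D.~Luo, and A.~Thalmaier. Stochastic differential equations with coefficients in Sobolev spaces. \emph{J. Funct. Anal.}, 259:1129--1168, 2010.

\bibitem{GLN} L.~Galeati, J.-M. Leahy, and T.~Nilssen. On the well-posedness of (nonlinear) rough continuity equations. arXiv:2502.04982, 2025.

\bibitem{GT} D.~Gilbarg and N.~S. Trudinger. \emph{Elliptic partial differential equations of second order}. Springer, second edition, 1983.

\bibitem{GK} I.~Gy\"ongy and N.~Krylov. Existence of strong solutions for It\^o's stochastic equations via approximations. \emph{Probab. Theory Related Fields}, 105:143--158, 1996.

\bibitem{IW} N.~Ikeda and S.~Watanabe. \emph{Stochastic differential equations and diffusion processes}. North-Holland, second edition, 1989.

\bibitem{Jabin} P.-E. Jabin. Differential equations with singular fields. \emph{J. Math. Pures Appl.}, 94:597--621, 2010.

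\bibitem{Kunita} H.~Kunita. \emph{Stochastic flows and stochastic differential equations}. Cambridge University Press, 1990.

\bibitem{LBL} C.~Le~Bris and P.-L. Lions. Existence and uniqueness of solutions to Fokker--Planck type equations with irregular coefficients. \emph{Comm. Partial Differential Equations}, 33:1272--1317, 2008.

\bibitem{LBLbook} C.~Le~Bris and P.-L. Lions. \emph{Parabolic equations with irregular data and related issues}. De Gruyter, 2019.

\bibitem{LJR} Y.~Le~Jan and O.~Raimond. Integration of Brownian vector fields. \emph{Ann. Probab.}, 30:826--873, 2002.

\bibitem{McShane} E.~J. McShane. Stochastic differential equations and models of random processes. In \emph{Proc. Sixth Berkeley Symp. Math. Statist. Probab.}, volume III, pages 263--294, 1972.

\bibitem{MT} G.~N. Milstein and M.~V. Tretyakov. \emph{Stochastic numerics for mathematical physics}. Springer, 2004.

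\bibitem{Nash} J.~Nash. Continuity of solutions of parabolic and elliptic equations. \emph{Amer. J. Math.}, 80:931--954, 1958.

\bibitem{Nualart} D.~Nualart. \emph{The Malliavin calculus and related topics}. Springer, second edition, 2006.

\bibitem{RST} C.~Rigoni, E.~Stepanov, and D.~Trevisan. Lie brackets of nonsmooth vector fields and commutation of their flows. arXiv preprint, November 2020.

\bibitem{SV} D.~W. Stroock and S.~R.~S. Varadhan. On the support of diffusion processes with applications to the strong maximum principle. In \emph{Proc. Sixth Berkeley Symp. Math. Statist. Probab.}, volume III, pages 333--359, 1972.

\bibitem{Tsirelson} B.~S. Tsirelson. An example of a stochastic differential equation having no strong solution. \emph{Theory Probab. Appl.}, 20:416--418, 1975.

\bibitem{WZ} E.~Wong and M.~Zakai. On the convergence of ordinary integrals to stochastic integrals. \emph{Ann. Math. Statist.}, 36:1560--1564, 1965.

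\bibitem{Zhang10} X.~Zhang. Stochastic flows of SDEs with irregular coefficients and stochastic transport equations. \emph{Bull. Sci. Math.}, 134:340--378, 2010.

\bibitem{Zhang13} X.~Zhang. Well-posedness and large deviation for degenerate SDEs with Sobolev coefficients. \emph{Rev. Mat. Iberoam.}, 29:25--52, 2013.

\end{thebibliography}

\end{document}
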